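\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cw}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The Dirichlet problem for fully nonlinear SPDEs]{Controlled barriers and the Dirichlet problem\\ for fully nonlinear stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
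We solve the Dirichlet problem for fully nonlinear parabolic equations driven by a Brownian noise which is nonlinear in the gradient, using barriers controlled by the noise. For nondegenerate superlinear Hamiltonians, all continuous boundary data are attained, even when the equation is of first order. For a convex Hamiltonian this holds in every bounded open set. Both facts are false for smooth drivers. Hamiltonians of linear growth are treated under uniform ellipticity, which cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}

We study boundary value problems of the form
\begin{equation}\label{eq:main}
\left\{
\begin{array}{ll}
du=F(t,x,u,Du,D^2u)\,dt+\sum_{i=1}^m H^i(Du)\circ dW^i_t, & (t,x)\in\co:=(0,\infty)\times\Omega,\\[2pt]
u=g, & (t,x)\in\partial\co,
\end{array}
\right.
\end{equation}
where $\Omega\subset\R^d$ is a bounded open set, $F$ is degenerate elliptic and $W$ is a path of an $m$-dimensional Brownian motion. The continuous function $g$ contains both the initial and the lateral data.

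\smallskip

The literature covers the following situations:
\begin{itemize}
\item On the whole space, Lions and Souganidis \cite{LS1,LS2,LS3} have built a theory of pathwise viscosity solutions, valid for any continuous $W$ when each $H^i$ is a difference of convex functions. See \cite{Se1,So} for later developments.
\item Gassiat and Seeger \cite{GS} have extended this theory to the homogeneous Neumann condition in convex domains.
\item The Dirichlet condition has been studied for uniformly parabolic linear and semilinear equations whose noise is \emph{linear} in $Du$. Continuity at the boundary is already delicate there. It is due to Krylov \cite{Kr1,Kr2} and Gerencs\'er \cite{Ge}, and Schauder estimates hold under a compatibility condition on the noise \cite{Du}. Energy methods also give Sobolev solutions of coercive It\^o equations in divergence form with a Lipschitz gradient noise \cite{DMS}.
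\end{itemize}
We know of no well-posedness result for \eqref{eq:main} in the Lions--Souganidis setting, even for $du=\Delta u\,dt+|Du|^2\circ dW$ in a ball.

\smallskip

The case of a smooth driver is not encouraging. For $\partial_tu=|Du|^2$ in the unit ball, with initial value $1-|x|$ and zero lateral data, the Hopf--Lax solution leaves its boundary values at once. Boundary values may be lost for $\partial_t u=\Delta u+|Du|^q$ as well, when $q>2$ \cite{BD,PS}. One then settles for a relaxed boundary condition \cite{BP,Is}. Uniqueness for this condition rests on knowing where the characteristics enter the domain, and this information is meaningless when $W$ is Brownian.

\smallskip

It turns out that the Brownian problem behaves better than its smooth approximations. Let $H$ grow at most like $|p|^q$. Our main result, Theorem \ref{thm:main}, says that almost surely \eqref{eq:main} has, for every $g$, a unique solution which is continuous on $\ol\co$ and equal to $g$ at \emph{every} point of $\partial\co$, in each of the following cases:
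\begin{itemize}
\item[(a)] There is one Hamiltonian, convex and coercive of order $q>1$. Here $\Omega$ is an arbitrary bounded open set, and $F$ may be degenerate or zero.
\item[(b)] There are several, possibly nonconvex, Hamiltonians and $q>1$. The domain has exterior balls, and $|H|$ has exact order $q$ in the normal directions. Again $F$ may be degenerate.
\item[(c)] One has $q=1$, the domain has exterior balls and $F$ is uniformly elliptic.
\end{itemize}
For instance, by (a) one can prescribe the values of a solution of $du=\Delta u\,dt+|Du|^2\circ dW$ at the center of a punctured ball, in any dimension. When $\partial\Omega=\partial\ol\Omega$, the solution is also the uniform limit of the relaxed solutions driven by any smooth approximation of $W$. Proposition \ref{prop:counter} shows that $q=1$ is not allowed in (a) and (b), and that ellipticity is needed in (c). We do not treat Hamiltonians depending on $x$ or $u$.

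\smallskip

Our method starts from the idea of Gubinelli, Tindel and Torrecilla \cite{GTT}, who work on the whole space. Their test functions are paths controlled by $W$, whose noisy part is dictated by the equation and whose drift $\psi^t$ is free:
\begin{equation}\label{eq:controlled}
d\psi=H(D\psi)\cdot dW+\psi^t\,dt .
\end{equation}
They produce such paths by composing ordinary test functions with a rough flow, and they stress that no adaptedness is needed. For a nonlinear $H$ we replace this composition by an inf-convolution with a convex solution of the noisy part. These convex solutions come from the Hopf formula, as in \cite{LS2,Se2,GS}. We use the resulting test functions as barriers, started at times which anticipate the noise. The argument has three steps:

\smallskip

\noindent\textit{(i)} An oscillation of $W$ in a suitable direction lowers a subsolution on a full neighborhood of a boundary point. In case (a) the barrier grows out of a single point, from a time at which $W$ is maximal. That a decrease of $W$ yields one-sided bounds for convex Hamiltonians is known from the regularization results \cite{GG,LS4} on the whole space.

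\smallskip

\noindent\textit{(ii)} If $q>1$, the later motion of $W$ cannot undo this gain completely, because small slopes travel much more slowly than large ones. A fixed fraction of the gain survives, and at the relevant scales $F$ is negligible.

\smallskip

\noindent\textit{(iii)} Before every time, a positive proportion of all scales contains such an oscillation. This is a variant of Krylov's square root law \cite{Kr1,Kr2}. The gains therefore multiply.

\smallskip

\noindent In case (c), the gain at each scale comes from the diffusion, as in Krylov's linear theory.

\smallskip

Section \ref{sec:prelim} collects the assumptions and some facts on convex kernels and Brownian paths. Viscosity solutions in a domain are defined and compared in Section \ref{sec:visc}. Section \ref{sec:one} proves the gain at one scale, and Section \ref{sec:dir} solves the Dirichlet problem.

\smallskip

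\noindent\textbf{Notations:} we write $\delta W_{st}=W_t-W_s$, and $K^*(z)=\sup_p\{p\cdot z-K(p)\}$ for the Legendre transform. The open ball of radius $r$ centered at $0$ is $B_r$, and $|X|$ is the operator norm of a symmetric matrix. The supremum and the infimum of $\mathrm{tr}(aX)$ over $\Lambda^{-1}I\le a\le\Lambda I$ are denoted by $\cm^+(X)$ and $\cm^-(X)$.

\section{Convex kernels and Brownian scales}\label{sec:prelim}

\subsection{Assumptions}
The datum $g$ is a bounded function on $[0,\infty)\times\R^d$ with a modulus of continuity $\omega_g$. Any continuous function on the parabolic boundary of $(0,T)\times\Omega$ has such an extension. Throughout, $\Lambda\ge1$ is a constant. On $F$ we impose natural growth and the usual structure condition of \cite{CIL}.

\begin{hyp}\label{hyp:F}
The function $F(t,x,r,p,X)$ is continuous for $t\ge 0$ and $x\in\ol\Omega$, nonincreasing in $r$, nondecreasing in $X$, and
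\[
|F(t,x,r,p,X)|\le\Lambda(1+|r|+|p|^2+|X|).
\]
For each $T$ there is a modulus $\omega$ such that, for $t,|r|\le T$ and $\alpha>0$,
\begin{equation}\label{eq:structure}
F(t,x,r,\alpha(x-y),X)-F(t,y,r,\alpha(x-y),Y)\le\omega(\alpha|x-y|^2+|x-y|)
\end{equation}
whenever
\begin{equation}\label{eq:matrix}
-3\alpha\begin{pmatrix}I&0\\0&I\end{pmatrix}\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3\alpha\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.
\end{equation}
\end{hyp}

\begin{hyp}\label{hyp:H}
We have $H(0)=0$, and there is $q\ge1$ such that each $H^i$ is the difference of two convex functions bounded above by $C(1+|p|^q)$.
\end{hyp}

This covers $|p|^q$ for all $q\ge1$. For $q>1$ it also covers every $C^2$ function vanishing at $0$ with $|D^2H(p)|\le C(1+|p|)^{q-2}$.

Subtracting supporting planes at $0$, we can write $H^i(p)=h^i_+(p)-h^i_-(p)+b^i\cdot p$, with $h^i_\pm$ convex, nonnegative and zero at $0$. Put $G(p)=\sum_i(h^i_+(p)+h^i_-(p)+|b^i\cdot p|)$. After enlarging $\Lambda$,
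\begin{equation}\label{eq:G}
G+\xi\cdot H\ \text{ is convex and nonnegative for }|\xi|\le1,\qquad G(p)\le\Lambda(|p|+|p|^q).
\end{equation}
In particular $|H|\le G$. We set $\Gamma(p)=G(p)+\frac12|p|^2$. For $|\xi|\le\ga$ we have $\frac\ga2|p|^2\le\ga\Gamma+\xi\cdot H\le2\ga\Gamma$, and hence
\begin{equation}\label{eq:conj}
0\le(2\ga\Gamma)^*(z)\le(\ga\Gamma+\xi\cdot H)^*(z)\le\frac{|z|^2}{2\ga}.
\end{equation}
As $\ga\to0$, the function $(2\ga\Gamma)^*$ tends to $+\infty$ uniformly outside each neighborhood of $0$.

We say that $x_0\in\partial\Omega$ has an exterior ball with unit normal $\nu$ if $x_0-\rho\nu+B_\rho$ does not meet $\Omega$ for some $\rho>0$.

\begin{hyp}\label{hyp:cases}
One of the following holds.
\begin{itemize}
\item[(a)] $m=1$, $q>1$, $H$ is convex and $H(p)\ge\Lambda^{-1}|p|^q-\Lambda$.
\item[(b)] $q>1$, and each point of $\partial\Omega$ has an exterior ball whose normal satisfies
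\[
\liminf_{N\to\pm\infty}|N|^{-q}|H(N\nu)|>0.
\]
\item[(c)] $q=1$, each point of $\partial\Omega$ has an exterior ball, and
\[
\cm^-(X)-\Lambda(1+|r|+|p|)\le F(t,x,r,p,X)\le\cm^+(X)+\Lambda(1+|r|+|p|).
\]
\end{itemize}
\end{hyp}

Hypotheses \ref{hyp:F} and \ref{hyp:H} are in force from now on. Hypothesis \ref{hyp:cases} is not used before Section \ref{sec:one}.

\subsection{Kernels}
Let $\ck$ be the set of functions $K:\R^d\to\R$ such that, for some $c>0$, the function $K-c|p|^2+\xi\cdot H$ is convex for all $|\xi|\le c$. It contains $\ga G+\ka|p|^2+\xi\cdot H$ whenever $\ka>0$ and $|\xi|<\ga$.

If $K\in\ck$ and $\xi$ is small, then $K+\xi\cdot H\in\ck$. The supremum defining $(K+\xi\cdot H)^*(z)$ is then attained at a single point $p$, which is locally bounded and hence continuous in $(\xi,z)$. Consequently
\begin{equation}\label{eq:C1}
(\xi,z)\mapsto(K+\xi\cdot H)^*(z)\quad\text{is $C^1$ for small $\xi$, with gradient }(-H(p),p).
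\end{equation}

\begin{defn}
Let $W$ be a continuous path and $I$ a relatively open interval of $[0,\infty)$. A kernel on $I$ is a family $\Phi_t=(K-W_t\cdot H)^*$ such that $K-W_t\cdot H\in\ck$ for all $t\in I$.
\end{defn}

By \eqref{eq:C1}, a kernel solves $d\Phi=H(D\Phi)\cdot dW$ when $W$ is $C^1$. We shall also use that $(K_1+K_2)^*(z)=\min_y\{K_1^*(z-y)+K_2^*(y)\}$ for finite convex functions $K_1,K_2$.

\subsection{Preliminary results on Brownian paths}
We first describe the oscillations that we need.

\begin{lem}\label{lem:A}
For each integer $j\ge1$ there is $r_j>0$ such that the set $\ca_j$ of paths $W\in C([0,1];\R^m)$ with the following properties has Wiener measure at least $1-2^{-24}$.

\noindent\emph{(i)} For each unit vector $e$ there is $s\in(0,1]$ such that $\max_{[0,s]}|W|<1/j$ and $e\cdot W_s>\max(|W_s|/2,r_j)$.

\noindent\emph{(ii)} If $m=1$, then $h_t=\max_{[0,1]}W-W_t$ satisfies $h_1\ge r_j$ and $\int_0^1h_t^{-2+1/j}dt\le1/r_j$.
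\end{lem}

\begin{proof}
It suffices to show that almost every path has these properties for some $r_j>0$. By scaling and Blumenthal's law, $W$ visits each open cone at arbitrarily small times. This holds for all open cones at once, since it is enough to consider countably many. So for each $e$ there is $s$ with $\max_{[0,s]}|W|<1/j$ and $e\cdot W_s>|W_s|/2$. The same $s$ works for nearby vectors, and (i) follows by compactness of the sphere.

For (ii), $h_t$ is the maximum of two independent variables distributed as $|W_t|$ and $|W_{1-t}|$. Thus $\mathbb P(h_t\le r)\le r^2/\sqrt{t(1-t)}$, and the integral has finite expectation. Finally $h_1>0$ almost surely.
\end{proof}

For $t>0$ put $s_n=s_n(t)=(\lfloor4^nt\rfloor-2)4^{-n}$, so that $4^n(t-s_n)\in[2,3)$. Given a constant $L$, we call the scale $n$ \emph{$j$-good for $t$} if
\[
\big(2^n\,\delta W_{s_n,\,s_n+4^{-n}r}\big)_{r\in[0,1]}\in\ca_j\quad\text{and}\quad 2^n\osc(W;[s_n,t])\le L .
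\]

\begin{lem}\label{lem:good}
There is $L=L(m)\ge1$ such that the following holds almost surely. For all $j$ and $T$, and all large enough $M$, every $t\in[4^{-M},T]$ has at least $M/2$ scales $n\in(M,2M]$ which are $j$-good.
\end{lem}

\begin{proof}
Fix integers $j,T,M$. The vector $(s_n)_{M<n\le2M}$ is determined by $\lfloor16^Mt\rfloor$, so it takes at most $T16^M$ values. Fix one of them. The intervals $[s_n,s_n+4^{-n}]$ lie in $(t-3\cdot4^{-n},t-4^{-n}]$ and are therefore disjoint. Hence the first requirement fails for $M/4$ scales or more with probability at most $2^M(2^{-24})^{M/4}=32^{-M}$.

Let $X_n=2^n\osc(W;[s_n,s_{n+1}])$, where for $n=2M$ the right endpoint is replaced by $s_{2M}+3\cdot4^{-2M}$. These variables are independent, and $\mathbb E e^{X_n}\le C(m)$. For $L$ large it follows that $\sum_nX_n\le LM/8$ outside an event of probability $32^{-M}$. In that case
\[
\sum_n2^n\osc(W;[s_n,t])\le\sum_n\sum_{k\ge n}2^{n-k}X_k\le\frac{LM}4,
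\]
so the second requirement fails for at most $M/4$ scales. Since $\sum_M16^M32^{-M}<\infty$, the Borel--Cantelli lemma concludes the proof.
\end{proof}

We denote by $\cw$ the set of paths $W$ such that $W$ and $-W$ satisfy the conclusion of Lemma \ref{lem:good}. It has full Wiener measure and depends only on $m$.

\section{Viscosity solutions in a domain}\label{sec:visc}

In this section $W$ is any continuous path.

\subsection{Test functions}
Our test functions are the inf-convolutions $\min_y\{\Phi_t(x-y)+\vp(t,y)\}$ of a kernel with a function $\vp\in C^{1,2}$. It is convenient to let the kernel act on the solution instead. This gives a localized form of the definition used for nonsmooth Hamiltonians in \cite{GS}.

\begin{defn}\label{def:sub}
Let $u:\ol\co\to\R$ be locally bounded and upper semicontinuous, extended by $-\infty$ outside $\ol\co$. A point of $\ol\co$ is called \emph{active} if it belongs to $\co$ or if $u>g$ there. Given a kernel $\Phi$ and a closed ball $B$ meeting $\ol\Omega$, set
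\begin{equation}\label{eq:U}
U(t,y)=\max_{x\in B}\{u(t,x)-\Phi_t(x-y)\}.
\end{equation}
We call $u$ a subsolution if the following holds for all $\Phi$, $B$ and $\vp\in C^{1,2}$. Assume that $U-\vp$ has a local maximum at $(t_0,y_0)$, and that all maximizers $x$ in $U(t_0,y_0)$ are interior to $B$, with $(t_0,x)$ active. Then for one of them
\begin{equation}\label{eq:visc}
\partial_t\vp(t_0,y_0)\le F\big(t_0,x,u(t_0,x),D\vp(t_0,y_0),D^2\vp(t_0,y_0)\big).
\end{equation}
We call $v$ a supersolution if $-v$ is a subsolution for the data
\begin{equation}\label{eq:sym}
-F(t,x,-r,-p,-X),\qquad H(-p),\qquad -W,\qquad -g.
\end{equation}
A solution of \eqref{eq:main} is a function $u\in C(\ol\co)$ which is a subsolution and a supersolution, and which equals $g$ on $\partial\co$.
\end{defn}

For supersolutions, \eqref{eq:U} becomes $V(t,y)=\min_{x\in B}\{v(t,x)+\Psi_t(y-x)\}$ with $\Psi_t=(K+W_t\cdot H)^*$. The change \eqref{eq:sym} preserves our hypotheses, so we state most results for subsolutions only. Notice that a subsolution is allowed to exceed $g$ on $\partial\co$. Our task is to show that for $W\in\cw$ it does not.

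Most of our barriers have the form
\begin{equation}\label{eq:psi}
\psi_t(x)=\Big(J_t+\frac{\ka_t}2|\cdot|^2\Big)^*(x-z),\qquad J_t=J-W_t\cdot H,\qquad t\in I.
\end{equation}
Here $z\in\R^d$, $\ka$ is positive and $C^1$, $J(0)=0$, and $J_t+c|\cdot|^2\in\ck$ for all $c>0$ and $t\in I$. If $p=D\psi_t(x)$, then $v=x-z-\ka_tp$ belongs to the subdifferential $\partial J_t(p)$, and
\begin{equation}\label{eq:grad}
\psi_t(x)=\frac{\ka_t}2|p|^2+J_t^*(v),\qquad J_t^*(v)\ge0 .
\end{equation}

\begin{rem}
By \eqref{eq:C1}, the derivative of $\psi$ with respect to $W_t$ is $H(D\psi)$. For smooth $J$ and $H$, Taylor's formula shows that $\psi$ is a controlled test function in the sense of \cite{GTT}, with drift $\psi^t=-\frac12\dot\ka|D\psi|^2$ in \eqref{eq:controlled}. Its second order coefficient $DH^i\cdot D^2\psi\,DH^k$ is symmetric in $(i,k)$, so the L\'evy area plays no role.
\end{rem}

\begin{lem}\label{lem:test}
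Let $u$ be a subsolution, $\psi$ as in \eqref{eq:psi}, $c\in C^1(I)$ and $B$ a closed ball meeting $\ol\Omega$. Assume that the maximum of $u-\psi-c$ over $I\times B$ is attained at time $t_0$, and that all maximum points $(t_0,x)$ are active, with $x$ interior to $B$. Then at one of them, with $p=D\psi_{t_0}(x)$,
\[
\dot c_{t_0}\le\tfrac12\dot\ka_{t_0}|p|^2+F\big(t_0,x,u(t_0,x),p,2I/\ka_{t_0}\big).
\]
\end{lem}

\begin{proof}
For $t$ near $t_0$, let $\Phi_t=(J_t+\frac14\ka_{t_0}|\cdot|^2)^*$ and $\vp(t,y)=c_t+|y-z|^2/(2\ka_t-\ka_{t_0})$. Then
\begin{equation}\label{eq:infconv}
\psi_t(x)+c_t=\min_y\{\Phi_t(x-y)+\vp(t,y)\}.
\end{equation}
Let $y_0$ be optimal in \eqref{eq:infconv} for one of the maximum points. Then $U-\vp$ is maximal at $(t_0,y_0)$. Each maximizer $x$ in $U(t_0,y_0)$ gives a maximum point of $u-\psi-c$ for which $y_0$ is optimal, and so $D\vp(t_0,y_0)=D\psi_{t_0}(x)=p$. At $(t_0,y_0)$ we have $\partial_t\vp=\dot c-\frac12\dot\ka|p|^2$ and $D^2\vp=2I/\ka$. The claim is now \eqref{eq:visc}.
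\end{proof}

\begin{lem}\label{lem:initial}
Every subsolution satisfies $u(0,\cdot)\le g(0,\cdot)$ on $\ol\Omega$.
\end{lem}

\begin{proof}
Suppose that $u(0,x_0)>c>g(0,x_0)$. Choose $\tau>0$ and a closed ball $B$ centered at $x_0$ such that $g<c$ on $[0,\tau]\times B$, and let $S$ be the maximum of $u-c$ on this set. Take $\psi_t(x)=(\ga\Gamma-\delta W_{0t}\cdot H)^*(x-x_0)$, with $\ga$ so small that $(2\ga\Gamma)^*(x-x_0)\ge S$ on $\partial B$. Reduce $\tau$ so that $|\delta W_{0t}|<\ga$ on $[0,\tau]$.

Let $C\ge S/\tau$. By \eqref{eq:conj}, the maximum of $u-\psi-c-Ct$ over $[0,\tau]\times B$ is positive, and all maximum points are active, with $t<\tau$ and $x\notin\partial B$. Lemma \ref{lem:test} gives $C\le F(t,x,u,p,2I/\ga)$, where $|p|^2\le2S/\ga$ by \eqref{eq:grad}. This is false for large $C$.
\end{proof}

\subsection{Smooth drivers and stability}
When $W$ is $C^1$, a \emph{relaxed solution} is a viscosity solution with the boundary condition in the sense of \cite[Section 7]{CIL}. That is, it is a locally bounded function on $\ol\co$ whose upper envelope satisfies the usual subsolution inequality, relative to $\ol\co$, at all its active points, and symmetrically for its lower envelope. Every relaxed solution satisfies
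\begin{equation}\label{eq:bound}
|u(t,x)|\le\|g\|_\infty+\Lambda t,
\end{equation}
as one sees by testing with $\pm(\Lambda t+\eta/(T-t))$ and letting $\eta\to0$. Relaxed solutions exist by Perron's method between the two functions $\pm(\|g\|_\infty+\Lambda t)$; see \cite{Is} and \cite[Section 4]{CIL}. No comparison principle is needed for this. The bump construction also works on $\partial\co$, since the supersolution property can fail there only at points where the lower envelope is below $g$.

\begin{lem}\label{lem:cons}
If $W$ is $C^1$, the upper envelope $u$ of a relaxed solution is a subsolution in the sense of Definition \ref{def:sub}.
\end{lem}

\begin{proof}
In the situation of Definition \ref{def:sub}, take any maximizer $x_0$ and put $z=x_0-y_0$. Varying $y$ gives $D\vp(t_0,y_0)=D\Phi_{t_0}(z)=:p$. Moreover $u(t,x)-\Phi_t(z)-\vp(t,x-z)$ has a local maximum at $(t_0,x_0)$, and $\partial_t\Phi_{t_0}(z)=H(p)\cdot\dot W_{t_0}$ by \eqref{eq:C1}. The two terms containing $\dot W$ cancel in the usual viscosity inequality, which leaves \eqref{eq:visc}.
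\end{proof}

\begin{lem}\label{lem:stab}
Let $W^n\to W$ locally uniformly, and let $\Omega_n$ be a nondecreasing sequence of open sets with union $\Omega$. Let $u_n$ be subsolutions for $(W^n,\Omega_n)$, bounded on $[0,T]\times\ol\Omega_n$ uniformly in $n$ for each $T$. Then
\[
\ol u(t,x)=\limsup_{n\to\infty,\ (t',x')\to(t,x)}u_n(t',x')
\]
is a subsolution for $(W,\Omega)$.
\end{lem}

\begin{proof}
Take $\Phi,B,\vp,t_0,y_0$ as in Definition \ref{def:sub} for $\ol u$. We may assume that the maximum is strict. For large $n$, $\Phi^n_t=(K-W^n_t\cdot H)^*$ is a kernel on a fixed neighborhood of $t_0$, and $\Phi^n\to\Phi$ locally uniformly. Define $U_n$ from $u_n$ and $\Phi^n$ by \eqref{eq:U}. The upper relaxed limit of $U_n$ is at most $U$. Equality holds at $(t_0,y_0)$, because there is an interior maximizer. Hence, along a subsequence, $U_n-\vp$ has local maxima $(t_n,y_n)\to(t_0,y_0)$ with $U_n(t_n,y_n)\to U(t_0,y_0)$.

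Let $x_n$ be any maximizers in $U_n(t_n,y_n)$, and suppose that $x_n\to x$ along a further subsequence. Then
\[
\ol u(t_0,x)\ge\lim u_n(t_n,x_n)=U(t_0,y_0)+\Phi_{t_0}(x-y_0)\ge\ol u(t_0,x).
\]
So $x$ is a maximizer in $U(t_0,y_0)$ and $u_n(t_n,x_n)\to\ol u(t_0,x)$. It follows that, for large $n$, all maximizers in $U_n(t_n,y_n)$ are interior to $B$ and active for $u_n$. We write \eqref{eq:visc} for $u_n$ and pass to the limit.
\end{proof}

\subsection{Comparison}
The next proof localizes the argument of \cite{LS3}. The noise cancels when the kernels of a subsolution and of a supersolution are combined.

\begin{prop}\label{prop:comp}
Let $u$ be a subsolution and $v$ a supersolution, with $u\le v$ on $\partial\co$. Then $u\le v$ on $\ol\co$.
\end{prop}

\begin{proof}
Otherwise $u-v-\eta/(T-t)$ has a positive maximum over $[0,T)\times\ol\Omega$, for some $T,\eta>0$. By \cite[Lemma 3.1]{CIL}, the maximum points of
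\begin{equation}\label{eq:double}
u(t,x)-v(t,x')-\frac\alpha2|x-x'|^2-\frac\eta{T-t}
\end{equation}
satisfy $\alpha|x-x'|^2\to0$ as $\alpha\to\infty$, and they lie in $(0,T)\times\Omega^2$ for large $\alpha$. Fix such an $\alpha$.

As $\ga\to0$, the function $\Theta_\ga=(2\ga\Gamma+\frac1{2\alpha}|\cdot|^2)^*$ converges locally uniformly to $\frac\alpha2|\cdot|^2$. Replace the quadratic term of \eqref{eq:double} by $\Theta_\ga(x-x')$, and let $(t_\ga,x_\ga,x'_\ga)$ be a maximum point. Along a subsequence it converges to a maximum point $(\hat t,\hat x,\hat x')$ of \eqref{eq:double}. For $t$ near $t_\ga$ consider the kernels
\[
\Phi_t=(\ga\Gamma-\delta W_{t_\ga t}\cdot H)^*,\qquad\Psi_t=(\ga\Gamma+\delta W_{t_\ga t}\cdot H)^*,
\]
and define $U,V$ with a ball containing $\ol\Omega$ in its interior. For these $t$,
\[
\min_{y,y'}\Big\{\Phi_t(x-y)+\frac\alpha2|y-y'|^2+\Psi_t(y'-x')\Big\}=\Theta_\ga(x-x').
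\]
Thus $U(t,y)-V(t,y')-\frac\alpha2|y-y'|^2-\eta/(T-t)$ has a positive local maximum at $(t_\ga,y_\ga,y'_\ga)$, where $(y_\ga,y'_\ga)$ is optimal above for $(t_\ga,x_\ga,x'_\ga)$. By \eqref{eq:conj}, $(y_\ga,y'_\ga)\to(\hat x,\hat x')$.

Again by \eqref{eq:conj}, $U\ge u$. So for $y$ near $\hat x$ the maximizers in $U(t,y)$ satisfy $|x-y|\le\rho_\ga$, where $\rho_\ga\to0$. They lie in $\Omega$, and $u(t,x)\ge U(t,y)$. Hence, near $(t_\ga,y_\ga)$, the function $U$ is an ordinary viscosity subsolution of
\[
\partial_tU=F^\ga(t,y,U,DU,D^2U),\qquad F^\ga(t,y,\cdot)=\max_{|x-y|\le\rho_\ga}F(t,x,\cdot).
\]
Likewise $V$ is a supersolution for $F_\ga$, defined with a minimum. We apply the parabolic theorem on sums \cite[Theorem 8.3]{CIL} and use the monotonicity in $r$. This gives $X,Y$ satisfying \eqref{eq:matrix} such that
\[
\frac\eta{T^2}\le F^\ga(t_\ga,y_\ga,r,p,X)-F_\ga(t_\ga,y'_\ga,r,p,Y),\qquad p=\alpha(y_\ga-y'_\ga),\quad r=U(t_\ga,y_\ga).
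\]
All arguments stay bounded as $\ga\to0$, and the bound on $r$ does not depend on $\alpha$. In the limit, \eqref{eq:structure} yields $\eta/T^2\le\omega(\alpha|\hat x-\hat x'|^2+|\hat x-\hat x'|)$. This is false for large $\alpha$.
\end{proof}

\section{Decay at one scale}\label{sec:one}

We now assume Hypothesis \ref{hyp:cases}. The next definition lists what a subsolution looks like after zooming in at a good scale. The zoom itself is done in Section \ref{sec:dir}. In the present section, $F,H,G,W,\Omega$ denote the rescaled data, and constants depend only on $d,m,q,\Lambda$ unless stated otherwise.

\begin{defn}\label{def:norm}
Let $R\ge1$, $j\ge1$ and $\ep\in(0,1)$. Let $w$ be a subsolution for times in $(0,t_*)$, where $t_*\in[2,3)$. We call $w$ \emph{$(R,j,\ep)$-normalized} if \eqref{eq:G} and the following conditions hold.
\begin{itemize}
\item[(N1)] $w$ is upper semicontinuous and at most $1$ on $Q=[0,t_*)\times\ol B_R$, and the points of $Q$ where $w>0$ are active.
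\item[(N2)] $W_0=0$, $W|_{[0,1]}\in\ca_j$ and $\osc(W;[0,t_*])\le L$.
\item[(N3)] If $q>1$, then $G(p)\le\ep|p|+\Lambda|p|^q$. At the points of $Q$ where $w>0$,
\[
F(t,x,w,p,X)\le\begin{cases}\ep(1+|p|^2+|X|)&\text{if }q>1,\\ \cm^+(X)+\ep(1+|p|)&\text{if }q=1.\end{cases}
\]
\item[(N4)] In case (a), $0\notin\ol\Omega$, $H$ is convex and $H(p)\ge\Lambda^{-1}|p|^q-\ep$. In cases (b) and (c), $x\cdot\nu>-\ep$ on $\ol\Omega\cap\ol B_R$ for a unit vector $\nu$. In case (b), also $|H(\nu)|\ge\Lambda^{-1}$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:one}
There exist $R$, $j$, $\ep$ and $\theta\in(0,1/2]$ such that every $(R,j,\ep)$-normalized $w$ satisfies
\[
w\le1-\theta\quad\text{on }[1,t_*)\times\ol B_\theta .
\]
\end{prop}

The proof occupies the rest of the section.

\subsection{Superlinear Hamiltonians}
In this subsection $q>1$, $R=2\Lambda L+3$, and $w$ is $(R,j,\ep)$-normalized. We begin by comparing $w$ with a controlled barrier.

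\begin{lem}\label{lem:barrier}
Let $0\le s<s'\le t_*$, $\ga>\sup_{s\le t<s'}|\delta W_{st}|$, $c\ge0$, and
\[
\psi_t(x)=(\ga\Gamma-\delta W_{st}\cdot H)^*(x-z).
\]
If $w\le c+\psi$ on $\{s\}\times\ol B_R$ and on $[s,s')\times\partial B_R$, then $w\le c+\psi+3\ep(1+4/\ga)$ on $[s,s')\times\ol B_R$.
\end{lem}

\begin{proof}
Let $c_t=c+\ep(1+4/\ga)(t-s)+\eta/(s'-t)$ with $\eta>0$, and suppose that $w-\psi-c_t$ has a positive maximum. At each maximum point we have $t>s$, $|x|<R$, $w>0$ and $\psi\le1$. By \eqref{eq:grad}, $|D\psi|^2\le2/\ga$ there. Lemma \ref{lem:test} and (N3) give $\dot c_t\le\ep(1+4/\ga)$, a contradiction. Let $\eta\to0$.
\end{proof}

The next lemma is step (ii) of the introduction.

\begin{lem}\label{lem:persist}
For each $\eta\in(0,1)$ there are $\theta\in(0,1/2]$ and $\ep_0>0$ with the following property. If $\ep\le\ep_0$ and
\begin{equation}\label{eq:hole}
w(s,\cdot)\le1-\eta\ \text{ on }B_\eta\quad\text{for some }s\in[0,1],
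\end{equation}
then $w\le1-\theta$ on $[s,t_*)\times\ol B_\theta$.
\end{lem}

\begin{proof}
We use Lemma \ref{lem:barrier} with $s'=t_*$, $\ga=L+1$ and $z=0$. If $2\ga\ep\le\eta/2$, then (N3) gives $2\ga\Gamma(p)\le\frac\eta2|p|+C|p|^{q\wedge2}$ for $|p|\le1$. By \eqref{eq:conj},
\[
\psi_t(x)\ge\mu:=\max_{0\le\lambda\le1}\Big(\frac{\lambda\eta}2-C\lambda^{q\wedge2}\Big)\quad\text{for }|x|\ge\eta .
\]
Since $q>1$, we have $0<\mu\le\eta/2$. So Lemma \ref{lem:barrier} applies with $c=1-\mu$. As $\psi_t(x)\le|x|^2/2$, it yields $w\le1-\mu+|x|^2/2+15\ep$. For small $\ep$ we can take $\theta=\mu/2$.
\end{proof}

It remains to produce \eqref{eq:hole}. In case (a), one point outside $\ol\Omega$ is enough.

\begin{lem}\label{lem:a}
In case (a) there are $j$ and $\eta$ such that \eqref{eq:hole} holds for all small $\ep$.
\end{lem}

\begin{proof}
Choose $j$ such that $\sigma=2-1/j>2/q$, and put $\mu=\frac12(1-\frac2{q\sigma})$. Let $s_0<1$ be the last time at which $W$ attains its maximum over $[0,1]$. Then $h_t=W_{s_0}-W_t$ is positive on $I=(s_0,s')$ for some $s'\in(1,2)$. On $I$ we define
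\[
\ka_t=\sqrt\ep\,(t-s_0)^{1-\mu},\qquad\psi_t=\Big(h_tH+\frac{\ka_t}2|\cdot|^2\Big)^* .
\]
This is of the form \eqref{eq:psi}, since $H$ is convex. Taking $p=x/R$ in the Legendre transform gives $\psi_t\ge R-2\Lambda L-1>1$ on $\partial B_R$. As $t\downarrow s_0$, $\psi_t\to+\infty$ uniformly outside each neighborhood of $0$, while $w=-\infty$ near $x=0$. So $w<\psi$ on $\ol B_R$ for $t$ close to $s_0$.

Next we bound $p=D\psi_t(x)$ at points where $\psi_t(x)\le1$. By \eqref{eq:grad}, $h_tH^*(v)\le1$ for some $v\in\partial H(p)$. Convexity gives $|v||p|\ge H(p)\ge\Lambda^{-1}|p|^q-1$, and \eqref{eq:G} gives $H^*(v)\ge C^{-1}|v|^{q/(q-1)}-C$. Hence $H^*(v)\ge C^{-1}|p|^q-C$, and
\[
1+|p|^2\le C_1(1+h_t^{-2/q}).
\]
Accordingly, set
\[
c_t=\int_{s_0}^t\Big[C_1(\dot\ka_r+\ep)(1+h_r^{-2/q})+\frac{2\ep}{\ka_r}\Big]dr .
\]
By H\"older's inequality and Lemma \ref{lem:A}(ii),
\[
\int_{s_0}^1(r-s_0)^{-\mu}h_r^{-2/q}dr\le\Big(\int_0^1r^{-1/2}dr\Big)^{2\mu}\Big(\int_{s_0}^1h_r^{-\sigma}dr\Big)^{1-2\mu}\le C .
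\]
Therefore $c$ is finite and $C^1$ on $I$, and $c_1\le C\sqrt\ep$.

Suppose that $w-\psi-c-\eta'/(s'-t)$ has a positive supremum over $I\times\ol B_R$, for some $\eta'>0$. By the first paragraph it is attained, and only at points with $|x|<R$, $w>0$ and $\psi\le1$. Lemma \ref{lem:test} and (N3) then give $\dot c+\eta'/(s'-t)^2\le\dot c$, which is absurd. Hence $w\le\psi+c$. Finally $r_j\le h_1\le L$, so that (N4) yields
\[
w(1,x)\le(h_1H)^*(x)+c_1\le C|x|^{q/(q-1)}+L\ep+C\sqrt\ep .
\]
This implies \eqref{eq:hole} with $s=1$.
\end{proof}

In case (b) we place a barrier tangent to the boundary, and let a small increment of $W$ push it into the domain.

\begin{lem}\label{lem:b}
In case (b) there are $j$ and $\eta$ such that \eqref{eq:hole} holds for all small $\ep$.
\end{lem}

\begin{proof}
By \eqref{eq:G} and convexity, $\Gamma$ and $H$ have a Lipschitz constant $C_0\ge1$ on $\ol B_2$ which depends only on $q$ and $\Lambda$. Let $\ga=1/(2C_0)$ and fix $j\ge8\Lambda C_0^3$. Apply Lemma \ref{lem:A}(i) to $e=-H(\nu)/|H(\nu)|$. We get $s\in(0,1]$ such that $\xi=W_s$ satisfies
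\begin{equation}\label{eq:xi}
r_j<|\xi|<\frac1j,\qquad\xi\cdot H(\nu)\le-\frac{|\xi|}{2\Lambda},
\end{equation}
and $\max_{[0,s']}|W|<\ga$ for some $s'\in(s,2)$.

Pick $v\in\partial(\ga\Gamma)(\nu)$. Then $|v|\le1/2$, and $c_0=(\ga\Gamma)^*(v)=v\cdot\nu-\ga\Gamma(\nu)$ lies in $[0,1]$. Define
\[
\psi_t(x)=(\ga\Gamma-W_t\cdot H)^*(x+v),\qquad c=1-c_0+\ep .
\]
Taking $p=\nu$ in the Legendre transform, we get $c+\psi_0(x)\ge1+\ep+\nu\cdot x\ge1$ on $\ol\Omega\cap\ol B_R$. Taking $p=(x+v)/|x+v|$, we get $\psi_t\ge R-\frac12-2\ga C_0\ge1$ on $\partial B_R$. Lemma \ref{lem:barrier} on $[0,s')$ thus gives $w(s,\cdot)\le c+\psi_s+C\ep$.

To estimate $\psi_s$, consider the convex function
\[
f(p)=\ga\Gamma(p)-v\cdot p-\frac\ga2|p-\nu|^2-\xi\cdot H(p).
\]
The sum of its first three terms is minimal at $\nu$. So $f(p)\ge f(\nu)-C_0|\xi||p-\nu|$ for $|p-\nu|\le1$, and by convexity for all $p$. Since $f(\nu)=-c_0-\xi\cdot H(\nu)$, we obtain
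\[
\psi_s(x)=\sup_p\Big\{p\cdot x-f(p)-\frac\ga2|p-\nu|^2\Big\}\le c_0+\xi\cdot H(\nu)+|x|+C_0(|x|+C_0|\xi|)^2 .
\]
Our choice of $j$ gives $2C_0^3|\xi|^2\le|\xi|/(4\Lambda)$. Together with \eqref{eq:xi}, this shows that
\[
w(s,x)\le1-\frac{r_j}{4\Lambda}+|x|+2C_0|x|^2+C\ep,
\]
and \eqref{eq:hole} follows.
\end{proof}

Lemmas \ref{lem:persist}, \ref{lem:a} and \ref{lem:b} prove Proposition \ref{prop:one} in cases (a) and (b).

\subsection{Hamiltonians of linear growth}
When $q=1$ the noise displaces the boundary by a bounded amount, and the diffusion can act across this distance.

\begin{proof}[Proof of Proposition \ref{prop:one} in case (c)]
Let $\ga=L+1$, $\Phi_t=(\ga G+\frac12|\cdot|^2-W_t\cdot H)^*$ and $r=4\ga\Lambda+2$. By \eqref{eq:G} we have $\Phi_t\ge0$, $\Phi_t(0)=0$, and $\Phi_t(z)>1$ for $|z|\ge r$. Write $y'$ for the component of $y$ orthogonal to $\nu$, and set
\[
\chi(t,y)=(r+3)t-(y\cdot\nu+r+1)-|y'|^2,\qquad E=\{0\le t\le3,\ \chi\ge0,\ y\cdot\nu\ge-r-1\}.
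\]
The set $E$ is compact, and we choose $R$ such that $|y|\le R-r$ on $E$. Let
\[
\vp=1-\mu(e^{\lambda\chi}-1),\qquad\mu=e^{-3\lambda(r+3)},
\]
so that $\vp>0$ on $E$. Since $|D\chi|\ge1$, we can fix $\lambda\ge1$ so large that on $E$
\begin{equation}\label{eq:hopf}
\partial_t\vp-\cm^+(D^2\vp)-|D\vp|\ge\mu\lambda e^{\lambda\chi}(\lambda/\Lambda-C)\ge\mu .
\end{equation}

Take $j=1$ and $\ep<\mu$, and define $U$ from $w$ by \eqref{eq:U} with $B=\ol B_R$. Then $w\le U\le1$. Suppose that $U-\vp-\eta/(t_*-t)$ has a positive maximum over $E\cap\{t<t_*\}$ at $(t,y)$, for some $\eta>0$. There $U>0$, so every maximizer $x$ satisfies $w(t,x)>0$ and $|x-y|<r$. It is therefore active and interior to $B$, and (N4) gives $y\cdot\nu>-r-1$. We also have $\chi(t,y)>0$, because $\vp=1$ where $\chi=0$. These two inequalities force $t>0$. Thus $(t,y)$ is interior to $E$, and \eqref{eq:visc} together with (N3) contradicts \eqref{eq:hopf}.

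Hence $w\le\vp$ on $E\cap\{t<t_*\}$. For $t\ge1$ and $|y|\le1/2$ we have $\chi\ge1$, so that $\vp\le1-\mu$. We take $\theta=\mu$.
\end{proof}

\section{The Dirichlet problem}\label{sec:dir}

Iterating Proposition \ref{prop:one} along the good scales gives the boundary estimate.

\begin{prop}\label{prop:bdry}
Assume Hypothesis \ref{hyp:cases}, and let $W\in\cw$, $T>0$ and $A\ge\max(1,2\|g\|_\infty)$. Let $x_0\notin\ol\Omega$ in case (a), and $x_0\in\partial\Omega$ in cases (b) and (c). There are constants $C,\beta,\theta,M_0>0$ such that every subsolution with $|u|\le A/2$ on $[0,T+1]\times\ol\Omega$ satisfies
\begin{equation}\label{eq:bdry}
u(t,x)\le g(t,x_0)+\omega_g(C2^{-M/q})+A2^{-\beta M}
\end{equation}
for all integers $M\ge M_0$, all $t\in[4^{-M},T]$ and all $|x-x_0|\le\theta4^{-M}$. In case (a) the constants do not depend on $x_0$ or $\Omega$.
\end{prop}

\begin{proof}
In case (b), enlarge $\Lambda$ so that $|H(N\nu)|\ge\Lambda^{-1}N^q$ for large $N$, where $\nu$ is the normal at $x_0$. Take $R,j,\ep,\theta$ from Proposition \ref{prop:one}. Given $M$ and $t$, pick $t_0\in(t,t+16^{-M})$, and let $c_*$ be the maximum of $g$ over
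\[
Z=[t-4^{-M},t+4^{-M}]\times(x_0+\ol B_{RA2^{-M/q}}).
\]

\smallskip

\noindent\textit{Step 1: scaling.} Let $n>M$ be $j$-good for $t_0$, and let $2^{M-n}\le a\le A$. Put
\[
N=(2^na)^{1/q}\ge2^{M/q},\qquad\ell=\frac aN=a^{1-1/q}2^{-n/q}\le A2^{-M/q}.
\]
We claim that, if $M_0$ is large enough, then
\begin{equation}\label{eq:step}
\begin{aligned}
&u-c_*\le a&&\text{on }[t_0-3\cdot4^{-n},t_0)\times(x_0+\ol B_{R\ell})\\
\Longrightarrow\quad&u-c_*\le(1-\theta)a&&\text{on }[t_0-4^{-n},t_0)\times(x_0+\ol B_{\theta\ell}).
\end{aligned}
\end{equation}
With $s_n=s_n(t_0)$ and $t_*=4^n(t_0-s_n)$, define
\[
w(s,y)=\frac{u(s_n+4^{-n}s,\,x_0+\ell y)-c_*}a,\qquad\widetilde W_s=2^n\delta W_{s_n,\,s_n+4^{-n}s},
\]
\[
\widetilde H(p)=N^{-q}H(Np),\qquad\widetilde G(p)=N^{-q}G(Np),\qquad\widetilde F(\cdot,p,X)=aN^{-2q}F\Big(\cdot,Np,\frac{N^2}aX\Big),
\]
where the first three arguments of $F$ are the original time, position and value of $u$. For any function $K$ we have $a^{-1}K^*(\ell z)=(a^{-1}K(N\cdot))^*(z)$, and $a^{-1}2^{-n}=N^{-q}$. So this scaling maps the kernels of $(H,W)$ onto those of $(\widetilde H,\widetilde W)$, and $w$ is a subsolution for the rescaled data.

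Let us check Definition \ref{def:norm}. Property \eqref{eq:G} is preserved, since $N\ge1$. Condition (N1) follows from the assumption in \eqref{eq:step}, because the cylinder there lies in $Z$. Condition (N2) says that $n$ is good. If $q>1$, we have
\[
\widetilde G\le\Lambda(N^{1-q}|p|+|p|^q),\qquad\widetilde F\le C(\Lambda,A)N^{2-2q}(1+|p|^2+|X|).
\]
If $q=1$, we have $\widetilde F\le\cm^+(X)+C(\Lambda,A)N^{-1}(1+|p|)$. In case (a), $\widetilde H\ge\Lambda^{-1}|p|^q-\Lambda N^{-q}$. In cases (b) and (c), an exterior ball of radius $\rho$ becomes one of radius $\rho/\ell$, which contains $\ol B_R\cap\{y\cdot\nu\le-\ep\}$ as soon as $\rho/\ell>R^2/(2\ep)$. Hence (N3) and (N4) hold for large $M_0$, and Proposition \ref{prop:one} gives \eqref{eq:step}.

\smallskip

\noindent\textit{Step 2: iteration.} Fix an integer $n_0\ge1$ with $R2^{-n_0/q}\le\theta$. By Lemma \ref{lem:good} with horizon $T+1$, for large $M_0$ some residue class modulo $n_0$ contains scales $M<n_1<\dots<n_k\le2M$ which are $j$-good for $t_0$, with $k\ge M/(2n_0)$.

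Let $a_i=(1-\theta)^{i-1}A$ and $\ell_i=a_i^{1-1/q}2^{-n_i/q}$. Since $\theta\le1/2$, we have $a_i\ge2^{M-n_i}$. The assumption in \eqref{eq:step} holds for $(n_1,a_1)$. The conclusion for $(n_i,a_i)$ implies the assumption for $(n_{i+1},a_{i+1})$, because $R\ell_{i+1}\le\theta\ell_i$ and $3\cdot4^{-n_{i+1}}\le4^{-n_i}$. Finally $\ell_k\ge4^{-M}$ and $t\in[t_0-4^{-n_k},t_0)$. We conclude that
\[
u(t,x)\le c_*+A(1-\theta)^{M/(2n_0)}\quad\text{for }|x-x_0|\le\theta4^{-M},
\]
which gives \eqref{eq:bdry}.
\end{proof}

We now have all the ingredients of the well-posedness result.

\begin{thm}\label{thm:main}
Let $W$ belong to the set $\cw$, which has full Wiener measure. Let $\Omega$ be a bounded open set, assume Hypotheses \ref{hyp:F}, \ref{hyp:H} and \ref{hyp:cases}, and let $g$ be bounded and uniformly continuous. Then:

\smallskip

\noindent\emph{(i)} Problem \eqref{eq:main} has a unique solution $u$. In particular, $u\in C(\ol\co)$ and $u=g$ at every point of $\partial\co$.

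\smallskip

\noindent\emph{(ii)} Assume that $\partial\Omega=\partial\ol\Omega$, as is automatic in cases (b) and (c). If $C^1$ paths $W^n$ converge locally uniformly to $W$, then any corresponding relaxed solutions converge to $u$, uniformly on $[0,T]\times\ol\Omega$ for every $T$.

\smallskip

\noindent\emph{(iii)} Assume that $g$ is H\"older continuous, and let $x_0\in\partial\Omega$ and $0<t_1<T$. There are $C,\beta'>0$ such that $|u(t,x)-g(t,x_0)|\le C|x-x_0|^{\beta'}$ on $[t_1,T]\times\ol\Omega$. In case (a) they do not depend on $x_0$.
\end{thm}

\begin{proof}
Uniqueness follows from Proposition \ref{prop:comp}.

Suppose first that $\partial\Omega=\partial\ol\Omega$. We use the half-relaxed limits of \cite{BP}. Let $u_n$ be relaxed solutions for $C^1$ paths $W^n\to W$. By \eqref{eq:bound} and Lemmas \ref{lem:cons} and \ref{lem:stab}, their upper relaxed limit $\ol u$ is a subsolution. Their lower relaxed limit $\underline u\le\ol u$ is a supersolution.

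Lemma \ref{lem:initial} gives $\ol u\le g$ at $t=0$. Let $t>0$ and $x\in\partial\Omega$. In cases (b) and (c) we apply \eqref{eq:bdry} with $x_0=x$. In case (a) we apply it with a point $x_0\notin\ol\Omega$ such that $|x-x_0|\le\theta4^{-M}$. Letting $M\to\infty$, we get $\ol u(t,x)\le g(t,x)$. By the symmetry \eqref{eq:sym}, $\underline u\ge g$ on $\partial\co$. Proposition \ref{prop:comp} now shows that $\ol u=\underline u$. This function is a solution, and the equality of the two relaxed limits means that the convergence is locally uniform on $\ol\co$. This proves (ii), as well as (i) for such domains.

Now let $\Omega$ be arbitrary, in case (a). For large $n$ the sets $\Omega_n=\{x:\mathrm{dist}(x,\R^d\setminus\Omega)>1/n\}$ are nonempty and have exterior balls. So they carry solutions $u_n$, which satisfy \eqref{eq:bound}. By Lemma \ref{lem:stab}, the relaxed limits $\ol u$ and $\underline u$ are a subsolution and a supersolution in $\Omega$. A point $x_0\in\partial\Omega$ lies outside every $\ol\Omega_n$, so \eqref{eq:bdry} holds for $u_n$ with constants independent of $n$. Together with Lemma \ref{lem:initial} and the symmetry, this gives $\ol u\le g\le\underline u$ on $\partial\co$. We conclude as before.

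In all cases, $u$ satisfies \eqref{eq:bdry} and the symmetric lower bound at each $x_0\in\partial\Omega$; in case (a) they are inherited from the functions $u_n$ of the last paragraph. For $x\neq x_0$ close to $x_0$, choose $M$ with $\theta4^{-M-1}\le|x-x_0|<\theta4^{-M}$. This gives (iii), the other points being covered by \eqref{eq:bound}.
\end{proof}

\begin{rem}
The condition $\partial\Omega=\partial\ol\Omega$ cannot be omitted in (ii). For a smooth driver, a relaxed solution in a ball is also a relaxed solution in the punctured ball, whatever the values of $g$ at the center. The solution in (i) does take these values.
\end{rem}

Our last result concerns a Hamiltonian which meets all the requirements of (a) and (b) except $q>1$, and all those of (c) except ellipticity.

\begin{prop}\label{prop:counter}
Let $\Omega=B_1$, $F=0$, $H(p)=|p|$ and $g(t,x)=(1-|x|)_+$. Then, for almost every Brownian path, \eqref{eq:main} has no solution.
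\end{prop}

\begin{proof}
Almost surely there is $a\in(0,1/4)$ such that $W$ reaches $2a$, at a time $\tau$, before it reaches $-1/2$. Suppose that $u$ is a solution. For $0<\ka\le a/2$, let $\tau_\ka<\tau$ be the hitting time of $2a-\sqrt{2a\ka}$. The function
\[
\psi_t(x)=\Big((1-2a+W_t)|\cdot|+\frac\ka2|\cdot|^2\Big)^*(x)=\frac{(|x|-1+2a-W_t)_+^2}{2\ka},\qquad t<\tau_\ka,
\]
is of the form \eqref{eq:psi} for the data \eqref{eq:sym}. We have $a-\psi\le g$ at $t=0$, and also for $|x|=1$ and $t<\tau_\ka$. So for $\eta>0$, a positive maximum of $-u-\psi+a-\eta/(\tau_\ka-t)$ could be attained only in $\co$. Lemma \ref{lem:test} excludes this, since $F=0$. Hence $u\ge a-\psi$ up to time $\tau_\ka$, and $u(\tau_\ka,x)\ge a$ for $|x|=1-\sqrt{2a\ka}$. As $\ka\to0$, this contradicts the fact that $u$ is continuous on $[0,\tau]\times\ol B_1$ and vanishes for $|x|=1$.
\end{proof}

\begin{thebibliography}{99}

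\bibitem{BD} Barles, G., Da Lio, F.: \emph{On the generalized Dirichlet problem for viscous Hamilton--Jacobi equations.} J. Math. Pures Appl. \textbf{83} (2004), 53--75.

\bibitem{BP} Barles, G., Perthame, B.: \emph{Exit time problems in optimal control and vanishing viscosity method.} SIAM J. Control Optim. \textbf{26} (1988), 1133--1148.

\bibitem{CIL} Crandall, M., Ishii, H., Lions, P.-L.: \emph{User's guide to viscosity solutions of second order partial differential equations.} Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{DMS} Denis, L., Matoussi, A., Stoica, L.: \emph{$L^p$ estimates for the uniform norm of solutions of quasilinear SPDE's.} Probab. Theory Related Fields \textbf{133} (2005), 437--463.

\bibitem{Du} Du, K.: \emph{Schauder estimates and classical solutions of the Dirichlet problem for stochastic parabolic equations.} arXiv:2604.17973.

\bibitem{GG} Gassiat, P., Gess, B.: \emph{Regularization by noise for stochastic Hamilton--Jacobi equations.} arXiv:1609.07074.

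\bibitem{GS} Gassiat, P., Seeger, B.: \emph{The Neumann problem for fully nonlinear SPDE.} arXiv:2110.10337.

\bibitem{Ge} Gerencs\'er, M.: \emph{Boundary regularity of stochastic PDEs.} Ann. Probab. \textbf{47} (2019), 804--834.

\bibitem{GTT} Gubinelli, M., Tindel, S., Torrecilla, I.: \emph{Controlled viscosity solutions of fully nonlinear rough PDEs.} arXiv preprint, March 2014.

\bibitem{Is} Ishii, H.: \emph{A boundary value problem of the Dirichlet type for Hamilton--Jacobi equations.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{16} (1989), 105--135.

\bibitem{Kr1} Krylov, N. V.: \emph{Brownian trajectory is a regular lateral boundary for the heat equation.} SIAM J. Math. Anal. \textbf{34} (2003), 1167--1182.

\bibitem{Kr2} Krylov, N. V.: \emph{One more square root law for Brownian motion and its application to SPDEs.} Probab. Theory Related Fields \textbf{127} (2003), 496--512.

\bibitem{LS1} Lions, P.-L., Souganidis, P.: \emph{Fully nonlinear stochastic partial differential equations.} C. R. Acad. Sci. Paris S\'er. I Math. \textbf{326} (1998), 1085--1092.

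\bibitem{LS2} Lions, P.-L., Souganidis, P.: \emph{Fully nonlinear stochastic partial differential equations: non-smooth equations and applications.} C. R. Acad. Sci. Paris S\'er. I Math. \textbf{327} (1998), 735--741.

\bibitem{LS3} Lions, P.-L., Souganidis, P.: \emph{Uniqueness of weak solutions of fully nonlinear stochastic partial differential equations.} C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 783--790.

\bibitem{LS4} Lions, P.-L., Souganidis, P.: \emph{New regularity results and long time behavior of pathwise (stochastic) Hamilton--Jacobi equations.} arXiv:1909.05672.

\bibitem{PS} Porretta, A., Souplet, P.: \emph{Analysis of the loss of boundary conditions for the diffusive Hamilton--Jacobi equation.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{34} (2017), 1913--1923.

\bibitem{Se1} Seeger, B.: \emph{Perron's method for pathwise viscosity solutions.} arXiv:1605.01108.

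\bibitem{Se2} Seeger, B.: \emph{Approximation schemes for viscosity solutions of fully nonlinear stochastic partial differential equations.} arXiv:1802.04740.

\bibitem{So} Souganidis, P.: \emph{Pathwise solutions for fully nonlinear first- and second-order partial differential equations with multiplicative rough time dependence.} arXiv:1809.01748.

\end{thebibliography}
\end{document}
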